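\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vp}{\varphi}

\begin{document}

\title{The exact overlaps conjecture for analytic IFSs on $\mathbb{R}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80, 37C45}
\keywords{self-conformal measure, exact overlaps, random walk entropy, analytic IFS}

\begin{abstract}
Let $\mu$ be a self-conformal measure generated by finitely many real analytic contractions of an interval, with nonvanishing derivatives and no common fixed point. We prove that $\dim\mu=\min\{1,h/\chi\}$, where $h$ is the random walk entropy and $\chi$ is the Lyapunov exponent. No separation is assumed. In particular, the exact overlaps conjecture holds for analytic systems on the line, for both measures and sets. This removes the exponential separation hypothesis from a theorem of Rapaport.

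The self-similar case was settled recently by OpenAI and by Kittle and Kogler. We treat all the remaining systems by a different method, which uses nonlinearity to amplify arbitrarily small discrepancies between nearly equal compositions.
\end{abstract}

\maketitle

\section{Introduction and the main result}

\subsection{Background}

Write $I:=[0,1]$. By an \emph{analytic IFS} we mean a finite family $\Phi=\{\vp_i\}_{i\in\Lambda}$ of real analytic maps $\vp_i:I\to I$ with $0<|\vp_i'|<1$ on $I$. Its attractor is denoted by $K_\Phi$. Given a positive probability vector $p=(p_i)_{i\in\Lambda}$, the associated self-conformal measure is the Borel probability measure $\mu$ on $I$ determined by $\mu=\sum_ip_i\cdot\vp_i\mu$. Feng and Hu \cite{FH} proved that the local dimension of $\mu$ exists and is constant almost everywhere. Its value is denoted by $\dim\mu$.

For a word $w=i_1\dots i_n$ put $\vp_w:=\vp_{i_1}\circ\dots\circ\vp_{i_n}$ and $p_w:=p_{i_1}\cdots p_{i_n}$. With $H$ denoting Shannon entropy, the Lyapunov exponent and the random walk entropy are
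\[
\chi:=-\sum_{i\in\Lambda}p_i\int\log|\vp_i'|\,d\mu,
\qquad
h:=\lim_{n\to\infty}\frac1nH\Big(\sum_{w\in\Lambda^n}p_w\delta_{\vp_w}\Big).
\]
The system has \emph{exact overlaps} if $\vp_u=\vp_v$ for two distinct words of the same length. When it has none, $h=H(p)$. The exact overlaps conjecture, first posed for similarities, predicts that in this case
\begin{equation}\label{eq:expected}
\dim\mu=\min\{1,H(p)/\chi\}.
\end{equation}

Hochman \cite{Ho} proved \eqref{eq:expected} for similarities under exponential separation. This means that, for some $c>0$ and infinitely many $n$, distinct words of length $n$ give maps at uniform distance at least $c^n$. Hochman and Solomyak \cite{HS} obtained a version for M\"obius maps. Rapaport \cite{Ra} then proved \eqref{eq:expected} for every exponentially separated analytic IFS without a common fixed point. Criteria for exponential separation and genericity results were given in \cite{BKT,Ka}, and a holomorphic analogue of Rapaport's theorem was proved in \cite{FR}. Exponential separation is, however, strictly stronger than the absence of exact overlaps \cite{Ba,BK}.

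For similarities the conjecture has now been resolved, independently by OpenAI and by Kittle and Kogler.

\begin{thm}[\cite{OA}; {\cite[Theorem 1.1]{KK}}]\label{thm:ss}
Every self-similar measure $\mu$ generated by finitely many contracting similarities of $\R$ satisfies $\dim\mu=\min\{1,h/\chi\}$.
\end{thm}

Both proofs rest on an entropy inequality for sums of independent random variables, and its application depends on the commutativity of addition (see the discussion in \cite{KK}). The method has been extended to diagonal self-affine sets in \cite{Ra2}. To our knowledge, the conjecture has remained open for nonlinear systems, even for M\"obius maps and for polynomials with rational coefficients.

\subsection{The main result}

We determine the dimension for all analytic systems.

\begin{thm}\label{thm:main}
Let $\Phi$ be an analytic IFS on $I$ whose maps have no common fixed point, let $p$ be a positive probability vector, and let $\mu$ be the associated self-conformal measure. Then
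\[
\dim\mu=\min\{1,h/\chi\}.
\]
In particular, \eqref{eq:expected} holds whenever $\Phi$ has no exact overlaps.
\end{thm}

Theorem \ref{thm:ss} is used only when $\Phi$ is analytically conjugate to a self-similar system. The proof for all other systems is independent of \cite{KK,OA}.

If the maps have a common fixed point then $\mu$ is a point mass, so that case must be excluded. Analyticity cannot be replaced by $C^\infty$-smoothness either. To see this, let $\vp_0(x)=x/3$ and $\vp_1(x)=(x+2)/3$, and choose disjoint closed intervals $J_w\subset(1/3,2/3)$ indexed by $w\in\{0,1\}^*$. Let $\vp_2:=\vp_1+\sum_wf_w$, where the $f_w$ are sufficiently small nonzero smooth bumps supported in $\vp_w(J_w)$. On $J_w$, a composition is affected by a change between the letters $1$ and $2$ only at a position followed by the suffix $w$, with $2$ read as $1$. Hence $\{\vp_0,\vp_1,\vp_2\}$ has no exact overlaps. For uniform $p$ we get $h=\chi=\log3$, although $\mu$ is carried by the middle-thirds Cantor set.

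\subsection{Dimension of self-conformal sets}

Let $s(\Phi)$ be the zero of the pressure function $t\mapsto\lim_n\frac1n\log\sum_{w\in\Lambda^n}\|\vp_w'\|_I^t$, where $\|\cdot\|_E$ is the supremum norm on $E$.

\begin{cor}\label{cor:sets}
If an analytic IFS $\Phi$ has no exact overlaps and no common fixed point, then $\dim_HK_\Phi=\min\{1,s(\Phi)\}$.
\end{cor}

\begin{proof}
The upper bound comes from the natural covers. For the lower bound put $s:=s(\Phi)$, and give the system $\{\vp_w\}_{w\in\Lambda^n}$ the weights $\|\vp_w'\|_I^s/Z_n$, where $Z_n=2^{o(n)}$ is the normalizing constant. Its Lyapunov exponent $\chi_n$ grows linearly in $n$. By bounded distortion, the entropy of the weights is $s\chi_n+o(n)$. Apply Theorem \ref{thm:main} and let $n\to\infty$.
\end{proof}

\subsection{One-parameter families of analytic IFSs}

In \cite[Corollary 1.4]{Ra}, the exceptional parameters of a non-degenerate family are shown to form a set of Hausdorff dimension zero. Such families satisfy the hypothesis of the next statement.

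\begin{cor}
Let $\Phi_t=\{\vp_{i,t}\}_{i\in\Lambda}$, $t\in I$, be analytic IFSs such that $\vp_{i,t}(x)$ is real analytic on $I^2$. Suppose that some $\Phi_{t_0}$ has no exact overlaps and no common fixed point. Then, for all $t$ outside a countable set, $\dim_HK_{\Phi_t}=\min\{1,s(\Phi_t)\}$ and \eqref{eq:expected} holds for every positive $p$.
\end{cor}

\begin{proof}
By analyticity in $t$, each pair of distinct words of the same length gives an exact overlap for only finitely many $t$. The fixed points of the maps $\vp_{i,t}$ are analytic in $t$, so they all coincide for only finitely many $t$. Now use Theorem \ref{thm:main} and Corollary \ref{cor:sets}.
\end{proof}

\subsection{About the proof and structure of the paper}

Suppose that $\dim\mu<\min\{1,h/\chi\}$. We first couple two random codings so that, from some position on, they share a block $w$ of $m$ letters and code points related by a map $g\ne\id$ close to the identity. The difficulty is that there is no lower bound on the size of $g-\id$.

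Moving past the common block replaces $g$ by $g^w:=\vp_w^{-1}g\vp_w$. For a nonlinear system these conjugates are well spread out as $w$ varies, however small $g-\id$ may be. By resampling $w$ we obtain a new coupling, governed by $g^{w_1}(g^{w_2})^{-1}$, whose common block is many times longer. Under iteration, the block length eventually overtakes the logarithm of the reciprocal of the displacement. On the other hand, entropy increase shows that the displacement must stay superexponentially small in the block length. This is the contradiction.

Following nearby typical points until their difference becomes visible is reminiscent of the drift arguments of Ratner and of Benoist and Quint \cite{BQ}. Entropy increase enters through a result of \cite{Ra}, which is based on Hochman's inverse theorem \cite{Ho}. To handle maps $g$ with very many fixed points, we use local flows in the closure of a pseudogroup, an idea due to Shcherbakov, Nakai \cite{Na} and Rebelo \cite{Re}.

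Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:conj} shows that conjugates are spread out, and Section \ref{sec:flat} rules out displacements of exponential size. The couplings are constructed in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notations}

Fix $\Phi$, $p$ and $\mu$ as in Theorem \ref{thm:main}, and set
\[
d:=\dim\mu,\qquad\Delta:=H(p)-d\chi.
\]
Since there is no common fixed point, $K_\Phi$ is infinite. Logarithms are to base $2$. Implicit constants depend only on $\Phi$ and $p$ unless stated otherwise. Random words in $\Lambda^m$ have law $p^m$. The \emph{law} of a map under a finite measure is its pushforward, without normalization.

We write $\cD_n$ for the level-$n$ dyadic partition of $\R$, $H(\nu,\cD_n)$ for the corresponding entropy, and $D(\cdot\|\cdot)$ for relative entropy.

Let $\beta:=p^{\mathbb N}$, let $\sigma$ be the shift on $\Lambda^{\mathbb N}$, and let $\Pi$ be the coding map, so that $\Pi\beta=\mu$. For $\omega=(\omega_j)_{j\ge0}$ put
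\[
\omega[n,t]:=\omega_n\dots\omega_{n+t-1},\qquad\omega|_t:=\omega[0,t],\qquad x_n(\omega):=\Pi\sigma^n\omega.
\]
Let $\Psi_s$ be the set of words $w$ with $|\vp_w'(0)|\le2^{-s}$ having no proper prefix with this property. Then $\mu=\sum_{w\in\Psi_s}p_w\cdot\vp_w\mu$.

\subsection{Holomorphic estimates}

Put $U_j:=\{z\in\C:\operatorname{dist}(z,I)<j\epsilon_0\}$. We fix $0<\epsilon_0<1/10$ and an integer $A\ge2$ so that each $\vp_i$ extends holomorphically to $U_5$, where $\operatorname{Re}\vp_i'$ has constant sign and
\[
2^{-A}\le|\vp_i'|\le2^{-1/A}.
\]
We also fix $R:=2A+3$. Note that $\chi\le A<R$.

Each $\vp_w$ is univalent on $U_5$ and maps $U_j$ into itself for $j\le5$. By Koebe's theorems,
\begin{equation}\label{eq:bd}
|\vp_w'|\asymp|\vp_w'(0)|\quad\text{and}\quad\vp_w'',\vp_w'''=O(|\vp_w'(0)|)\quad\text{on }U_4.
\end{equation}
Moreover, for $z\in U_3$ and $|\tau|$ below a constant independent of $w$,
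\begin{equation}\label{eq:inv}
\vp_w^{-1}\big(\vp_w(z)+\tau\vp_w'(z)\big)=z+\tau+O(|\tau|^2).
\end{equation}

Let $f$ be holomorphic on $U_2$ with $|f|\le1$. By the two-constants theorem, each nondegenerate segment or disc $E\subset U_1$ has an exponent $\theta_E\in(0,1)$, independent of $f$, with $\|f\|_{U_1}\le\|f\|_E^{\theta_E}$. Put $\theta:=\min_i\theta_{\vp_i(I)}$. Applying this inequality one letter at a time gives
\begin{equation}\label{eq:two}
\|f\|_{U_1}\le\|f\|_{\vp_w(I)}^{\theta^m}\qquad\text{for }m\ge1\text{ and }|w|\le m.
\end{equation}
The following Cartan-type estimate is also standard.

\begin{lem}\label{lem:zeros}
Let $f$ be holomorphic on $U_2$, with $|f|\le1$ and $\|f\|_I\ge2^{-S}$ for some $S\ge1$. There is a set $Y$ of $O(S)$ points such that, if $0<r\le1/2$, $z\in U_1$ and $\operatorname{dist}(z,Y)\ge r$, then
\[
|f(z)|\ge r^{O(S)}\qquad\text{and}\qquad|f'(z)/f(z)|=O(S/r).
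\]
\end{lem}

\begin{proof}
Let $Y$ consist of the zeros of $f$ in $U_{3/2}$, with multiplicity. Identify $U_2$ with the unit disc and divide $f$ by the corresponding Blaschke factors. The quotient $F$ satisfies $|F|\le1$. On $I$ the moduli of the factors are bounded by a constant less than $1$, so $|Y|=O(S)$. The function $-\log|F|$ is nonnegative and harmonic on $U_{3/2}$, and it is at most $S$ somewhere on $I$. By Harnack's inequality, it and its gradient are $O(S)$ on $U_1$. Finally, on $U_1$ the factor vanishing at $y$ has modulus $\asymp|z-y|$ and bounded derivative.
\end{proof}

\subsection{Non-concentration}

Call $\Phi$ \emph{linear} if there is a real analytic $\kappa:I\to\R$, with nonvanishing derivative, such that all the maps $\kappa\vp_i\kappa^{-1}$ are affine. Call $\Phi$ \emph{projective} if there is a univalent $\kappa:U_5\to\C$ such that all the maps $\kappa\vp_i\kappa^{-1}$ are M\"obius. In the projective case we fix such a $\kappa$.

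Put $N_w:=\vp_w''/\vp_w'$. For a function $\xi:I\to\R$ put $\xi_w:=N_w+\vp_w'\cdot\xi\circ\vp_w$, so that $\xi_{vu}=(\xi_v)_u$. This action is the dual IFS of \cite{BKT}.

\begin{lem}\label{lem:nc}
Given $C\ge1$, there is $\alpha>0$ such that the following holds for all $m\ge1$, $x\in I$ and intervals $J$.
\begin{enumerate}
\item $\PP_{w\in\Lambda^m}\{\vp_w(x)\in J\}=O(|J|^\alpha+2^{-\alpha m})$. Hence $\mu(J)=O(|J|^\alpha)$.
\item If $\Phi$ is not linear and $\|\xi\|_I\le C$, then $\PP_{w\in\Lambda^m}\{\xi_w(x)\in J\}=O_C(|J|^\alpha+2^{-\alpha m})$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose two words of the same length $l$ whose images of $I$ are at distance $\eta>0$. If $|J|<\eta$, the condition $\vp_w(x)\in J$ excludes one of them as a prefix of $w$. Given the prefix of length $l$, the rest of $w$ satisfies a condition of the same form, with an interval of length at most $2^{Al}|J|$. Iterating until the word is exhausted or the interval has length $\eta$ proves (1).

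For a left-infinite word $\omega$, let $N_\omega$ be the limit of $N_u$ along the suffixes $u$ of $\omega$. By \eqref{eq:bd}, this function is holomorphic on $U_3$. Whenever $u$ is a suffix of $\omega$ and $v$ is any word,
\begin{equation}\label{eq:suffix}
\|\xi_{vu}-N_\omega\|_I=O_C(2^{-|u|/A}).
\end{equation}
Let $Y$ be the closed set of $x\in I$ at which $N_\omega(x)$ does not depend on $\omega$. The identity $N_{\omega i}=N_i+\vp_i'\cdot N_\omega\circ\vp_i$ shows that $\vp_i(Y)\subset Y$. If $Y\ne\emptyset$ then $K_\Phi\subset Y$, so all the $N_\omega$ equal a single function $N$. A solution of $\kappa''/\kappa'=N$ then satisfies $(\kappa\vp_i)''/(\kappa\vp_i)'=N$, so $\kappa\vp_i$ is an affine function of $\kappa$, and $\Phi$ is linear.

Thus in (2) we have $Y=\emptyset$. By compactness there is $\eta>0$ such that, for every $x\in I$, two of the values $N_\omega(x)$ differ by at least $3\eta$. By \eqref{eq:suffix}, if $l$ is large and $|J|<\eta$, then the condition $\xi_w(x)\in J$ excludes some word of length $l$ as a suffix of $w$. For $w=vu$ with $u\in\Lambda^l$ given, it confines $\xi_v(\vp_u(x))$ to an interval of length at most $2^{Al}|J|$. Now iterate as before.
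\end{proof}

\subsection{Typical sequences}

Put $q_w:=p_w\cdot d(\vp_w\mu)/d\mu$. Under $\beta$, the number $q_w(x)$ is the conditional probability that $\omega$ begins with $w$, given $\Pi\omega=x$. We need a uniform version of the results of Feng and Hu \cite{FH}, and we prove it by their method.

\begin{lem}\label{lem:typ}
There is a compact $\Omega\subset\Lambda^{\mathbb N}$ with $\beta(\Omega)>3/4$ on which the following hold uniformly. For integers $n,t\ge0$, with $w:=\omega[n,t]$ and $x:=x_n(\omega)$,
\begin{enumerate}
\item $p_w=2^{-H(p)t+o(n+t)}$ and $|\vp_w'(0)|=2^{-\chi t+o(n+t)}$;
\item $q_w(x)=2^{-\Delta t+o(n+t)}$;
\item $\mu(B(x,2^{-t}))=2^{-dt+o(n+t)}$;
\item $\beta\{\omega':\vp_{\omega'|_n}=\vp_{\omega|_n}\}=2^{-hn+o(n)}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Egorov's theorem it suffices to prove these asymptotics almost everywhere. Part (1) follows from Birkhoff's theorem and \eqref{eq:bd}. Part (4) follows from Kingman's subadditive theorem, as in \cite{KV}. The chain rule for densities gives $q_{\omega|_t}(\Pi\omega)=\prod_{j<t}q_{\omega_j}(x_j(\omega))$. So Birkhoff's theorem gives (2), with $\Delta':=-\int\log q_{\omega_0}(\Pi\omega)\,d\beta$ in place of $\Delta$.

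Put $B_t(\omega):=\vp_{\omega|_t}(U_1\cap\R)$ and
\[
r_t(\omega):=\frac{p_{\omega_0}\,\mu(B_{t-1}(\sigma\omega))}{\mu(B_t(\omega))}
=\frac{p_{\omega_0}\,\vp_{\omega_0}\mu(B_t(\omega))}{\mu(B_t(\omega))}\le1.
\]
By differentiation along intervals, $r_t(\omega)\to r(\omega):=q_{\omega_0}(\Pi\omega)$ almost everywhere. A finite family of intervals has a subfamily of multiplicity at most two with the same union. Hence $\beta\{\inf_tr_t<\epsilon\}\le2|\Lambda|\epsilon$ for all $\epsilon>0$. It follows that $e_k:=\sup_{t\ge k}|\log(r_t/r)|$ is integrable, and that $\int e_k\,d\beta\to0$. By telescoping,
\[
\mu(B_t(\sigma^n\omega))=p_w\prod_{j<t}r_{t-j}(\sigma^{n+j}\omega)^{-1}.
\]
Replacing each $r_{t-j}$ by $r$ changes the logarithm of the right side by at most
\[
\sum_{j<n+t}e_k(\sigma^j\omega)+k\max_{j<n+t}e_1(\sigma^j\omega).
\]
Birkhoff's theorem, followed by $k\to\infty$, gives
\[
\mu(B_t(\sigma^n\omega))=2^{-(H(p)-\Delta')t+o(n+t)}.
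\]
The interval $B_t(\sigma^n\omega)$ lies between two balls about $x$ with radii $\asymp|\vp_w'(0)|$. By (1), this yields (3) with $(H(p)-\Delta')/\chi$ in place of $d$. Taking $n=0$ identifies this number with $d$, so $\Delta'=\Delta$.
\end{proof}

We fix $\Omega$ from now on. For $y\in\R$ put
\[
\cU_{n,m}(y):=\{\omega[n,m]:\omega\in\Omega,\ |x_n(\omega)-y|\le2^{-Rm}\}.
\]

\begin{cor}\label{cor:count}
Fix $B\ge1$. As $m\to\infty$, the following hold uniformly over integers $0\le n,s,b\le Bm$.
\begin{enumerate}
\item $|\cU_{n,m}(y)|\le2^{\Delta m+o(m)}$ for every $y\in\R$.
\item The part of $x_n(\Omega)$ in any interval of length $O(2^{-s})$ can be covered by $2^{db+o(m)}$ intervals of length $2^{-s-b}$.
\end{enumerate}
\end{cor}

\begin{proof}
The intervals $\vp_u(I)$ with $u\in\cU_{n,m}(y)$ lie in one ball of radius $2^{-\chi m+o(m)}$ centred in $x_n(\Omega)$. So the weights $p_u=2^{-H(p)m+o(m)}$ have sum at most $2^{-d\chi m+o(m)}$, which gives (1). For (2), take a maximal $2^{-s-b}$-separated subset. Its points are the centres of disjoint balls of mass at least $2^{-d(s+b)-o(m)}$, all contained in a ball of mass at most $2^{-ds+o(m)}$.
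\end{proof}

\subsection{Relative products}

Let $Q$ be a finite measure on a standard Borel space, and let $\{Q_z\}$ be its disintegration over a Borel map $Z$. The relative product is
\[
Q\times_ZQ:=\int Q_z\times Q_z\,d(ZQ)(z).
\]
Both of its marginals equal $Q$, and the two values of $Z$ agree almost everywhere. The two copies of any other map $W$ are denoted by $W_1$ and $W_2$.

\begin{lem}\label{lem:rel}
Suppose that $W$ takes finitely many values, and that the law of $(Z,W)$ under $Q$ is at most a product $\zeta\times\pi$ of finite measures. Let $E(z,w)$ be a measurable family of sets with $\pi(E(z,w))\le\epsilon$. Then
\[
(Q\times_ZQ)\{W_2\in E(Z,W_1)\}\le\epsilon\|\zeta\|,
\]
where $\|\zeta\|$ is the total mass of $\zeta$.
\end{lem}

\begin{proof}
Let $a(z,w)\le\pi\{w\}$ be the density of the law of $(Z,W)$ with respect to $\zeta$ times counting measure, and put $a(z):=\sum_wa(z,w)$. The mass in question is
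\[
\int_{a(z)>0}\sum_{w_1}\frac{a(z,w_1)}{a(z)}\sum_{w_2\in E(z,w_1)}a(z,w_2)\,d\zeta(z)\le\epsilon\|\zeta\|.\qedhere
\]
\end{proof}

\section{Conjugates of maps close to the identity}\label{sec:conj}

Let $\cG_m$ be the set of holomorphic maps $g:U_2\to\C$, real on $U_2\cap\R$, with
\[
g\ne\id,\qquad\|g-\id\|_{U_2}\le1,\qquad\|g-\id\|_{U_1}\le2^{-Rm}.
\]
When $\Phi$ is projective, we also require $\kappa g\kappa^{-1}$ to be M\"obius on $\kappa(U_1)$.

Let $m$ be large, $g\in\cG_m$ and $f:=g-\id$. For a word $w$ with $m/3\le|w|\le m$ put
\[
g^w:=\vp_w^{-1}g\vp_w,\qquad t_w:=g^w-\id.
\]
Since $\vp_w(U_3)\subset U_1$, it follows from \eqref{eq:inv} that these maps are defined on $U_3$, where
\begin{equation}\label{eq:tw}
t_w=\big(1+O(2^{-m})\big)\frac{f\circ\vp_w}{\vp_w'},\qquad|t_w|\le2\cdot2^{-(A+3)m}.
\end{equation}
We prove two non-concentration estimates for $t_w$. The first, Proposition \ref{prop:tame}, is pointwise and has exponential precision, but requires some control of the zeros of $f$. The second, Proposition \ref{prop:wild}, has much weaker precision but needs no such control.

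\subsection{A pointwise estimate}

Put $\bar m:=\lfloor m/3\rfloor$. Call $v\in\Lambda^{\bar m}$ \emph{flat} for $g$ if $f\circ\vp_v$ has no zeros in $U_3$ and its logarithmic derivative has modulus at most $1$ there. In that case $|f\circ\vp_v|\asymp|f(\vp_v(0))|$ on $U_3$.

\begin{lem}\label{lem:flat}
There is $c_1>0$ such that the following holds for large $m$. Let $g\in\cG_m$. Suppose that $\Phi$ is projective, or that $\|g-\id\|_I\ge2^{-S}$ with $1\le S\le2^{c_1m}$. Then a random $v\in\Lambda^{\bar m}$ is flat for $g$ with probability at least $1-2^{-c_1m}$.
\end{lem}

\begin{proof}
In the second case, Lemma \ref{lem:zeros} gives a set $Y$ of $O(S)$ points such that $f'/f=O(S/r)$ at points of $U_{1/2}$ at distance at least $r$ from $Y$. In the projective case the same holds with $S=1$. Indeed, $f$ is the product of $\kappa g-\kappa$ and a holomorphic function of modulus $\asymp1$ on $U_1$, and $\kappa g-\kappa$ is a rational function of $\kappa$ with at most three finite zeros and poles.

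Take $r:=2^{-\bar m/(2A)}$, so that $|\vp_v'|\le r^2$. If $\operatorname{dist}(\vp_v(0),Y)\ge2r$, then the logarithmic derivative of $f\circ\vp_v$ is $O(Sr)$ on $U_3$. By Lemma \ref{lem:nc}(1), the remaining words have probability $O(S(r^\alpha+2^{-\alpha\bar m}))$. It now suffices to take $c_1$ small.
\end{proof}

The next statement is a variant of the non-concentration estimates for derivatives used in the study of Fourier decay \cite{BD,SS}.

\begin{prop}\label{prop:tame}
Suppose that $\Phi$ is not linear. There is $c_2>0$ such that, for large $m$, every $g\in\cG_m$, every flat word $v$, and all $x\in I$ and $y\in\R$,
\[
\PP_{u\in\Lambda^{m-\bar m}}\big\{|t_{vu}(x)-y|\le2^{-m}|y|\big\}\le2^{-c_2m}.
\]
\end{prop}

\begin{proof}
As $t_{vu}(x)\ne0$, we may assume that $y\ne0$. On $I$ define
\[
F:=\log|f\circ\vp_v/\vp_v'|,\qquad F_u:=F\circ\vp_u-\log|\vp_u'|.
\]
By flatness, Cauchy's estimate and \eqref{eq:bd}, the first two derivatives of these functions are $O(1)$. Also $-F_u'=\xi_u$, where $\xi:=-F'$.

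Write $u=u_1u_2u_3$ with $|u_1|=\bar m$ and $|u_2|=\lfloor m/(4A)\rfloor$, so that $|u_3|\ge m/5$. Put $z:=\vp_{u_2u_3}(x)$. By \eqref{eq:tw},
\[
\log|t_{vu}(x)|=F_{u_1}(z)-\log|\vp_{u_2u_3}'(x)|+O(2^{-m}).
\]
Our event therefore confines $F_{u_1}(z)$ to an interval of length $O(2^{-m})$ depending only on $u_2u_3$. Let $u_1'$ be an independent copy of $u_1$, and put $G:=F_{u_1}-F_{u_1'}$. By the Cauchy--Schwarz inequality, it is enough to show that the event $G(z)=O(2^{-m})$ has exponentially small probability.

Put $\eta:=2^{-|u_2|/(2A)}\ge2^{-m/4}$. Applying Lemma \ref{lem:nc}(2) to $u_1$, with the other words fixed, shows that $|G'(z)|\le\eta$ has exponentially small probability. If $|G'(z)|>\eta$, then $|G'|\ge\eta/2$ on all of $\vp_{u_2}(I)$, because this interval has length at most $\eta^2$. Fix $u_1,u_1',u_2$ with the latter property. Then $|(G\circ\vp_{u_2})'|\ge2^{-m/2-1}$ on $I$. So the condition $G(z)=O(2^{-m})$ confines $\vp_{u_3}(x)$ to an interval of length $O(2^{-m/2})$. Lemma \ref{lem:nc}(1) finishes the proof.
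\end{proof}

\subsection{Local flows}

Call $\Phi$ \emph{non-discrete} if some sequence of maps $\vp_v^{-1}\vp_{\tilde v}\ne\id$, defined on $U_2$, converges uniformly there to the identity. Let $\Gamma$ consist of all finite compositions of the maps $\vp_i:U_1\to\vp_i(U_1)$ and their inverses, each on its natural domain. The following lemma is in the spirit of \cite{Na,Re}.

\begin{lem}\label{lem:flows}
Suppose that $\Phi$ is non-discrete and not projective. Let $\xi$ be a polynomial with real coefficients. Let $E\subset U_1$ be a compact set whose trajectories under $\dot z=\xi(z)$ stay in $U_1$ up to time $1$. Then the time-one map is a uniform limit on $E$ of elements of $\Gamma$.
\end{lem}

\begin{proof}
Let $\fg$ be the set of holomorphic vector fields $\xi$ on $U_1$, real on the real axis, with the following property. For each compact $E\subset U_1$ and each $\epsilon>0$, there are $\tau\in(0,\epsilon)$ and $\gamma\in\Gamma$, defined on $E$, with $\|\gamma-\id-\tau\xi\|_E\le\epsilon\tau$.

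If $\xi\in\fg$ and $s>0$, then by Euler's method the iterates $\gamma^{\lfloor s/\tau\rfloor}$ approximate the flow map $\exp(s\xi)$, uniformly on any compact set whose trajectories stay in $U_1$ up to time $s$. So it suffices to show that $\fg$ contains all real polynomials.

The set $\fg$ is closed under locally uniform limits and positive scalar multiples. Inverting $\gamma$ shows that $-\fg=\fg$. Products and commutators of short-time flow maps show that $\fg$ is closed under sums and Lie brackets. Conjugating $\gamma$ by $\vp_i$ shows that $\fg$ is invariant under $\xi\mapsto\xi\circ\vp_i/\vp_i'$.

We claim that $\fg$ contains a field without zeros. Let $g=\vp_v^{-1}\vp_{\tilde v}\ne\id$ be very close to the identity on $U_2$. Write $\|g-\id\|_I=2^{-S}$ and put $m:=\lfloor\sqrt S\rfloor$. By \eqref{eq:two} we have $g\in\cG_m$, and by Lemma \ref{lem:flat} some $w\in\Lambda^m$ has a flat prefix. By \eqref{eq:tw}, $|t_w|\asymp|t_w(0)|$ on $U_3$. As $g\to\id$, a subsequence of $t_w/|t_w(0)|$ converges uniformly on $U_1$ to a field without zeros. This field lies in $\fg$, since $g^w=\vp_{vw}^{-1}\vp_{\tilde vw}$.

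Fix one map $\vp$ of $\Phi$, with fixed point $a\in I$ and multiplier $\lambda$. Its Koenigs coordinate $\kappa:=\lim_n\lambda^{-n}(\vp^n-a)$ is univalent on $U_5$ and real on the real axis. In the coordinate $y=\kappa(z)$, the algebra $\fg$ is invariant under $\xi(y)\mapsto\xi(\lambda y)$. If $cy^k$ is the first nonzero Taylor term of $\xi\in\fg$, then $\lambda^{-nk}\xi(\lambda^ny)\to cy^k$. Subtracting and repeating, we see that $\fg$ contains every monomial that occurs in one of its elements. By the claim it contains $1$, so it is closed under differentiation.

Suppose that no monomial of degree at least $3$ occurs. Then $\fg$ is the space of real polynomials in $y$ of degree at most $k$, for some $k\le2$. Each $\psi=\kappa\vp_i\kappa^{-1}$ satisfies $\psi^j/\psi'\in\fg$ for $0\le j\le k$, where $\psi^j$ denotes the pointwise power. If $k=0$, then $\psi$ is affine. If $k\ge1$, then $\psi$ and $\psi^k$ are rational of degree at most $k$, so $\psi$ is M\"obius. In both cases $\Phi$ is projective, contrary to assumption.

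Hence $\fg$ contains $1,y,y^2,y^3$. Since $[y^2,y^j]=(j-2)y^{j+1}$, it contains every real polynomial in $y$. The domain $\kappa(U_1)$ is simply connected and symmetric about $\R$. By Runge's theorem, $\fg$ therefore contains every holomorphic field on $U_1$ that is real on the real axis.
\end{proof}

Put $U^+:=U_1\cap\{\operatorname{Im}z>0\}$. All discs below are closed and have positive radius.

\begin{cor}\label{cor:move}
Suppose that $\Phi$ is non-discrete and not projective. Let $D,D'\subset U^+$ be discs, and let $\psi(z)=az+b$, with $a>0$, map $D$ onto $D'$. Let $F\subset U^+$ be a finite union of disjoint discs that avoids the convex hull of $D\cup D'$. Then some sequence in $\Gamma$ converges uniformly to $\psi$ near $D$ and to $\id$ near $F$.
\end{cor}

\begin{proof}
The map $\psi$ is the time-one map of an affine vector field that moves $D$ within the convex hull. Take this field near the convex hull and the zero field near $F$, and extend by reflection in $\R$. By Runge's theorem, the resulting field is a uniform limit of real polynomials on a neighbourhood of these disjoint convex sets. Apply Lemma \ref{lem:flows}.
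\end{proof}

\subsection{An estimate for arbitrary perturbations}

\begin{prop}\label{prop:wild}
Suppose that $\Phi$ is non-discrete and not projective. There is $c_3>0$ such that the following holds for large $m$. If $S\ge1$, $g\in\cG_m$ and $\|g-\id\|_I\ge2^{-S}$, then for every function $k:I\to\R$,
\[
\PP_{w\in\Lambda^m}\big\{\|g^w-k\|_I\le2^{-\theta^{-3m}S}\big\}\le2^{-c_3m}.
\]
\end{prop}

\begin{proof}
Suppose not. Then, along a sequence $m\to\infty$, there are $g,S,k$ for which the set $\cW$ of words in question has probability $2^{-o(m)}$. In this proof $w=w_1\dots w_m$ has law $p^m$ conditioned on $\cW$, and $j$ is an independent uniform integer in $(m/2,m]$. Put $f_j:=t_{w_1\dots w_j}$. We show that the relative sizes of $f_j$ on different sets are asymptotically $\Gamma$-invariant in law, and then that this is impossible.

\emph{Step 1: $f_j$ is almost determined by the later letters.} By \eqref{eq:tw} and \eqref{eq:two}, we have $\|f_j\|_I\ge2^{-\theta^{-m}S}$. So for each fixed disc $D\subset U_1$,
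\begin{equation}\label{eq:lower}
\|f_j\|_D\ge2^{-\theta^{-m}S/\theta_D}.
\end{equation}
Let $vu,v'u\in\cW$ with $|v|=|v'|=j$. Since $g^v\vp_u=\vp_ug^{vu}$ on $I$, and likewise for $v'$, we have $\|t_v-t_{v'}\|_{\vp_u(I)}\le2\cdot2^{-\theta^{-3m}S}$. By \eqref{eq:two},
\begin{equation}\label{eq:upper}
\|t_v-t_{v'}\|_{U_1}\le2\cdot2^{-\theta^{-2m}S}.
\end{equation}
The ratio of the right sides of \eqref{eq:upper} and \eqref{eq:lower} tends to zero.

\emph{Step 2: invariance.} A \emph{test set} is a compact $\mathbf E\subset U_1\times(0,\infty)$ whose projection to $U_1$ contains a disc. For test sets $\mathbf E,\mathbf F$, and for $\gamma\in\Gamma$ defined on their projections, put
\begin{gather*}
\gamma\mathbf E:=\{(\gamma(z),|\gamma'(z)|r):(z,r)\in\mathbf E\},\\
X_j(\mathbf E,\mathbf F):=\log\max_{(z,r)\in\mathbf E}\frac{|f_j(z)|}r-\log\max_{(z,r)\in\mathbf F}\frac{|f_j(z)|}r.
\end{gather*}
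By Step 1, $X_j(\mathbf E,\mathbf F)$ is uniformly within $o(1)$ of a function of $(j,w_{j+1},\dots,w_m)$. By \eqref{eq:tw}, on the event $w_j=i$ it equals $X_{j-1}(\vp_i\mathbf E,\vp_i\mathbf F)+o(1)$.

The relative entropy of the law of $w$ with respect to $p^m$ is $o(m)$. We apply the chain rule and Pinsker's inequality, reading $w$ first from left to right and then from right to left. Up to $o(1)$ in total variation, $w_j$ thus has law $p$ and is independent of $(j,w_1,\dots,w_{j-1})$. The same holds with $(j,w_{j+1},\dots,w_m)$ in place of the latter.

Write $\approx$ when the L\'evy distance between two laws tends to zero. For each $i\in\Lambda$ we obtain
\begin{align*}
X_j(\mathbf E,\mathbf F)&\approx\big(X_j(\mathbf E,\mathbf F)\mid w_j=i\big)
\approx\big(X_{j-1}(\vp_i\mathbf E,\vp_i\mathbf F)\mid w_j=i\big)\\
&\approx X_{j-1}(\vp_i\mathbf E,\vp_i\mathbf F)\approx X_j(\vp_i\mathbf E,\vp_i\mathbf F),
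\end{align*}
where the last relation holds because $j$ is uniform. It follows that $X_j(\mathbf E,\mathbf F)\approx X_j(\gamma\mathbf E,\gamma\mathbf F)$ for each fixed $\gamma\in\Gamma$ defined on the projections.

In particular, let $E,F$ be compact sets with nonempty interior in the domain of $\gamma$, and let $T>0$. Using $E\times\{1\}$ and $F\times\{1\}$, and putting $T':=2T\max_E|\gamma'|/\min_F|\gamma'|$, we get
\begin{equation}\label{eq:invar}
\PP\{\|f_j\|_{\gamma E}\le T'\|f_j\|_{\gamma F}\}\ge\PP\{\|f_j\|_E\le T\|f_j\|_F\}-o(1).
\end{equation}

\emph{Step 3: for disjoint discs $D,D'\subset U^+$, the ratio $\|f_j\|_{D'}/\|f_j\|_D$ is bounded in probability.} Let $D''\subset U^+$ be a slightly larger disc, concentric with $D'$ and disjoint from $D$. Given $l\ge2$, choose $l$ interior points of $D$ on the diameter perpendicular to the line joining the centres. Let $D_1,\dots,D_l\subset\operatorname{int}D$ be small disjoint discs about these points, and put $F_i:=\bigcup_{i'\ne i}D_{i'}$. If the radii are small enough, then $F_i$ avoids the convex hull of $D_i\cup D''$. Corollary \ref{cor:move} gives $\gamma_i\in\Gamma$ with $\gamma_i(D_i)\supset D'$ and $\gamma_i(F_i)\subset D$.

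The $l$ events $\|f_j\|_{D_i}>\|f_j\|_{F_i}$ are disjoint, so for each $m$ one of them has probability at most $1/l$. By \eqref{eq:invar}, there is $T_l$, independent of $m$, such that
\[
\PP\{\|f_j\|_{D'}\le T_l\|f_j\|_D\}\ge1-1/l-o(1).
\]

\emph{Step 4: the contradiction.} Fix discs $D,D'$ whose concentric doubles $2D,2D'$ are disjoint subsets of $U^+$. Put $\hat f:=f_j/\|f_j\|_{2D}$. Let $z\in D'$ and $0<\eta<1$. By Corollary \ref{cor:move}, there is $\gamma\in\Gamma$ with
\[
\gamma(D)\subset2D,\qquad\min_D|\gamma'|\ge1/2,\qquad z\in\gamma(D'),\qquad\max_{D'}|\gamma'|\le2\eta.
\]
By \eqref{eq:invar},
\[
\PP\{|\hat f(z)|\le8T\eta\}\ge\PP\{\|f_j\|_{D'}\le T\|f_j\|_D\}-o(1).
\]
Choosing $T$ large by Step 3, and then $\eta$ small, shows that $\hat f(z)\to0$ in probability for each $z\in D'$. By Step 3, $\|\hat f\|_{2D'}$ is bounded in probability, and hence so is the Lipschitz constant of $\hat f$ on $D'$. Using finite nets in $D'$, we conclude that $\|\hat f\|_{D'}\to0$ in probability. But Step 3 also says that $1/\|\hat f\|_{D'}$ is bounded in probability.
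\end{proof}

\section{Displacements of exponential size}\label{sec:flat}

The purpose of this section is the following proposition. It is the only place where $d<1$ is used. It is important that $c_4$ does not depend on $B$.

\begin{prop}\label{prop:end}
Suppose that $d<1$ and that $\Phi$ is not linear. There is $c_4>0$ such that, for every $B\ge1$, all $m\ge m(B)$, all $n\le Bm$ and all $g\in\cG_m$,
\[
(p^m\times\mu)\big\{(w,x):\|t_w\|_{U_3}>2^{-Bm}\text{ and }g^w(x)\in x_n(\Omega)\big\}\le2^{-c_4m}.
\]
\end{prop}

\subsection{Entropy increase with an exponential bound}

We use the following special case of \cite[Theorem 3.1]{Ra}, in which the polynomials have degree one and a common slope. That theorem assumes no separation.

\begin{thm}[Rapaport]\label{thm:inc}
Suppose that $d<1$. For each $0<\epsilon<1$ there is $\rho_0>0$ such that the following holds for all large $l$. If $\psi\in C^1(I)$ satisfies $\epsilon\le|\psi'|\le\epsilon^{-1}$, and $\nu$ is a probability measure on $[0,1]$ with $H(\nu,\cD_l)\ge\epsilon l$, then $H(\nu*\psi\mu,\cD_l)\ge(d+\rho_0)l$.
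\end{thm}

\begin{lem}\label{lem:exp}
Suppose that $d<1$. For each $0<\epsilon<1$ there is $\rho>0$ such that the following holds for all large integers $b$. Let $\psi\in C^1(I)$ satisfy $\epsilon\le|\psi'|\le\epsilon^{-1}$. Let $\nu$ be a finitely supported probability measure on $[-1,1]$ with $\nu(J)\le2^{-\epsilon b}$ for $J\in\cD_b$. If $E$ is a union of at most $2^{(d+\rho)b}$ members of $\cD_b$, then $(\nu*\psi\mu)(E)\le2^{-\rho b}$.
\end{lem}

\begin{proof}
Implicit constants here may depend on $\epsilon$. Choose $l$ large, then $\rho$ small, then $b$ large, and suppose that the conclusion fails. Let $(T,\omega)$ have the law $Q$ obtained by conditioning $\nu\times\beta$ on the event that $Y:=T+\psi(\Pi\omega)$ lies in $E$. Write $T_i:=\cD_i(T)$ and $Y_i:=\cD_i(Y)$. Then
\begin{equation}\label{eq:KL}
D(Q\|\nu\times\beta)\le\rho b,\qquad H(Y_b)\le(d+\rho)b,\qquad H(T_b\mid\omega)\ge(\epsilon-\rho)b.
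\end{equation}
The last bound holds because $D(Q\|\nu\times\beta)\ge-H(T_b\mid\omega)-\mathbb E\log\nu(T_b)$.

Let $v_i$ be the prefix of $\omega$ in $\Psi_i$, and let $\nu_i$ be the conditional law of $T$ given $(T_i,v_i)$. Sums and averages over $i$ will range over the multiples of $l$ in $[0,b-l]$. Since $(T_i,v_i)$ determines $Y$ up to $O(2^{-i})$,
\begin{equation}\label{eq:chain}
H(Y_b)\ge\sum_iH(Y_{i+l}\mid Y_i)\ge\sum_i\big(H(Y_{i+l}\mid T_i,v_i)-O(1)\big).
\end{equation}

Given $(T_i,v_i)$, let $\tau_i$ be the total variation distance between the conditional law of $(T_{i+l},v_{i+l})$ under $Q$ and its law under $\nu_i\times\beta(\cdot\mid v_i)$. These laws have the same first marginal. By convexity, their expected relative entropy is at most
\[
\mathbb E\,D\big(Q(v_{i+l}\in\cdot\mid T,v_i)\,\big\|\,\beta(v_{i+l}\in\cdot\mid v_i)\big).
\]
By the chain rule and \eqref{eq:KL}, the sum of these quantities is at most $\rho b$. By Pinsker's inequality, the average of $\mathbb E\tau_i$ is therefore $O(\sqrt{\rho l})$.

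Given $(T_i,v_i)$, under both laws $Y$ is within $O(2^{-i-l})$ of one function of $(T_{i+l},v_{i+l})$ that takes $O(2^l)$ values. The continuity bound for entropy in total variation gives
\begin{equation}\label{eq:block}
H(Y_{i+l}\mid T_i,v_i)\ge\mathbb E\,H(\nu_i*\psi\vp_{v_i}\mu,\cD_{i+l})-l\,\mathbb E\tau_i-O(1).
\end{equation}
By concavity, \eqref{eq:bd} and exact dimensionality, the entropy inside the expectation is always at least $H(\mu,\cD_l)-O(1)=dl-o(l)$. Moreover,
\[
\sum_i\mathbb E\,H(\nu_i,\cD_{i+l})\ge\sum_iH(T_{i+l}\mid T_i,\omega)\ge(\epsilon-\rho)b-l-2,
\]
while $H(\nu_i,\cD_{i+l})\le l$. Hence $H(\nu_i,\cD_{i+l})\ge\epsilon l/3$ with average probability at least $\epsilon/3$. On that event, after rescaling by $2^i$ and translating, Theorem \ref{thm:inc} shows that the entropy in \eqref{eq:block} is at least $(d+\rho_0)l-O(1)$. Here $\rho_0>0$ depends only on $\epsilon$, $\Phi$ and $p$. Now \eqref{eq:KL}--\eqref{eq:block} give
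\[
d+\rho\ge d+\epsilon\rho_0/3-o_{l\to\infty}(1)-O(\sqrt{\rho l})-O(l/b).
\]
This is false for our choice of parameters.
\end{proof}

\subsection{Proof of Proposition \ref{prop:end}}

We may assume that $\|t_w\|_{U_3}>2^{-Bm}$ for some $w\in\Lambda^m$. By \eqref{eq:tw} and \eqref{eq:two}, we then have $\|g-\id\|_I\ge2^{-(B+A+1)m/\theta}$, so Lemma \ref{lem:flat} applies. It thus suffices to prove an exponential bound conditionally on a flat prefix $v$ that has an extension $w$ as above.

Let $u$ range over $\Lambda^{m-\bar m}$, and let $s$ be the largest integer such that $\|t_{vu}\|_{U_3}\le2^{-s}$ for all $u$. Put $b:=(A+2)m$. By \eqref{eq:tw}, we have $b\le s\le Bm$. By flatness and \eqref{eq:tw}, any two values $|t_{vu}(z)|$ have ratio $O(2^{A(m-\bar m)})$. Hence
\begin{equation}\label{eq:tlow}
|t_{vu}|\ge2^{-s-Am}\quad\text{on }U_3,\text{ for all }u.
\end{equation}

Since $\mu=\sum_{e\in\Psi_s}p_e\cdot\vp_e\mu$, we may fix $e\in\Psi_s$ and replace $\mu$ by $\vp_e\mu$. Put $a:=\vp_e(0)$ and $\psi:=2^s(\vp_e-a)$, so that $|\psi'|\asymp1$. Let $\nu$ be the law of $2^st_{vu}(a)$. By \eqref{eq:tlow} and Proposition \ref{prop:tame}, we have $\nu(J)\le2^{-c_2m}$ for $J\in\cD_b$. Cauchy's estimate gives $t_{vu}'=O(2^{-s})$ on $I$, so for $x\in I$,
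\[
2^s\big(g^{vu}(\vp_e(x))-a\big)=\psi(x)+2^st_{vu}(a)+O(2^{-b}).
\]
Both sides are $O(1)$. By Corollary \ref{cor:count}(2), the condition $g^{vu}(\vp_e(x))\in x_n(\Omega)$ forces $\psi(x)+2^st_{vu}(a)$ into a fixed union of $2^{db+o(m)}$ members of $\cD_b$. We apply Lemma \ref{lem:exp} with $\epsilon$ depending only on $\Phi$ and $p$. For $m\ge m(B)$ it bounds the probability of this event by $2^{-\rho b}$, as required. \qed

\section{Proof of the main result}\label{sec:proof}

The following definition depends on a parameter $\delta>0$.

\begin{defn}
Let $n,m\ge1$ be integers and let $S\ge1$. An \emph{$(n,m,S)$-coupling} is a finite measure on triples $(\omega,\tilde\omega,g)\in\Omega\times\Omega\times\cL$, where $\cL\subset\cG_m$ and $|\cL|\le|\Lambda|^{2n}$, with the following properties.
\begin{itemize}
\item[(C1)] The laws of $\omega$ and of $\tilde\omega$ are at most $\beta$.
\item[(C2)] Almost everywhere,
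\[
\omega[n,m]=\tilde\omega[n,m],\quad x_n(\omega)=g(x_n(\tilde\omega)),\quad|x_n(\omega)-x_n(\tilde\omega)|\ge2^{-S}.
\]
\item[(C3)] For some probability measure $\pi$ on $\cL$, the laws of $(g,\sigma^n\omega)$ and of $(g,\sigma^n\tilde\omega)$ are at most $2^{\delta m}\pi\times\beta$.
\end{itemize}
\end{defn}

Since $\|g-\id\|_I\le2^{-Rm}$ for $g\in\cG_m$, every nonzero coupling satisfies
\begin{equation}\label{eq:obstruction}
S\ge Rm.
\end{equation}

\subsection{The initial coupling}

Under $\beta$, the conditional probability that $\vp_{\omega|_n}=\vp_v$, given $\Pi\omega=x$, is $\beta\{\omega':\vp_{\omega'|_n}=\vp_v\}\cdot q_v(x)/p_v$. For $v=\omega|_n$ and $x=\Pi\omega$ with $\omega\in\Omega$, Lemma \ref{lem:typ} shows that this equals
\begin{equation}\label{eq:post}
2^{-(h-d\chi)n+o(n)}.
\end{equation}
In particular, we recover the upper bound $d\chi\le h$.

\begin{prop}\label{prop:start}
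Suppose that $h>d\chi$. Then $\Phi$ is non-discrete. Moreover, there is an integer $L\ge1$ such that, for every $\delta>0$ and all large $m$, there is an $(Lm,m,S)$-coupling of mass at least $1/2$, for some $S\ge1$.
\end{prop}

\begin{proof}
Put $n:=Lm$, where $L>A(R+1)$ will be chosen below. Divide the words $v\in\{\omega|_n:\omega\in\Omega\}$ into classes according to
\begin{itemize}
\item the suffix $v^*$ of $v$ of length $A(R+1)m$, and
\item the dyadic intervals of level $\lceil\chi n\rceil+(R+1)m$ that contain $\vp_v(0)$ and $\vp_v'(0)$.
\end{itemize}
By Taylor's formula and \eqref{eq:bd}, for $z\in U_3$,
\[
\vp_v(z)=\vp_v(0)+\vp_v'(0)\Big(\frac{\vp_{v^*}(z)-\vp_{v^*}(0)}{\vp_{v^*}'(0)}+O(2^{-(R+1)m})\Big).
\]
The fraction is $O(1)$, and $|\vp_v'(0)|=2^{-\chi n+o(m)}$. So by \eqref{eq:inv}, for $v,\tilde v$ in the same class,
\begin{equation}\label{eq:class}
\|\vp_v^{-1}\vp_{\tilde v}-\id\|_{U_3}\le2^{-Rm}.
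\end{equation}

For $\omega\in\Omega$ put $v:=\omega|_n$ and $w:=\omega[n,m]$, let $\mathbf c$ be the class of $v$, and set $Z:=(\Pi\omega,\mathbf c,w)$. Let $Q:=\beta|_\Omega$, and let $(\omega,\tilde\omega)$ be distributed according to $Q\times_ZQ$. Put $\tilde v:=\tilde\omega|_n$ and $g:=\vp_v^{-1}\vp_{\tilde v}$. Then (C1) and the two equalities in (C2) hold. We obtain the other requirements by removing three sets of small mass.

First we remove the event $g=\id$. Given $\Pi\omega$, the pair $(\mathbf c,w)$ has at most
\[
|\Lambda|^{A(R+1)m+m}\,2^{2(R+1)m+o(m)}\le2^{C_0m}
\]
possible values, where $C_0$ is independent of $L$. Apply Lemma \ref{lem:rel} with $W=\vp_v$, with $\pi$ the counting measure, and with singletons for the sets $E$. By \eqref{eq:post}, the event $\vp_v=\vp_{\tilde v}$ has mass at most $2^{C_0m-(h-d\chi)Lm+o(m)}$. Fix $L$ so large that this tends to zero. Together with \eqref{eq:class}, this shows that $\Phi$ is non-discrete and that the remaining maps $g$ lie in $\cG_m$.

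Next we arrange (C3). Let $\zeta$ be the measure on $Z(\Omega)$ with density $p(\mathbf c)2^{d\chi n-\Delta m}$ with respect to $\mu$ times counting measure, where $p(\mathbf c):=\sum_{v\in\mathbf c}p_v$. Given $\mathbf c$, Lemma \ref{lem:typ} shows that $\Pi\omega$ ranges over a set of $\mu$-measure at most $2^{-d\chi n+o(m)}$. Given also $\Pi\omega$, the point $x_n(\omega)$ is determined up to $2^{-Rm}$, by \eqref{eq:class}. So $w$ has at most $2^{\Delta m+o(m)}$ values, by Corollary \ref{cor:count}(1). Therefore $\|\zeta\|\le2^{o(m)}$.

Remove those $z$ at which the density of $ZQ$ with respect to $\zeta$ is below $2^{-\delta m/2}$. This removes mass $o(1)$. On $\Omega$ we have
\[
q_{vw}(\Pi\omega)=2^{-\Delta(n+m)+o(m)}=p_v2^{d\chi n-\Delta m+o(m)}.
\]
Hence, for almost every remaining $z$, the $Q_z$-probability of each $v\in\mathbf c$ is at most $2^{\delta m}p_v/p(\mathbf c)$. It follows that the laws of $(v,\tilde v,\sigma^n\omega)$ and $(v,\tilde v,\sigma^n\tilde\omega)$ are at most $2^{\delta m}\pi_0\times\beta$, where $\pi_0$ gives mass $p_vp_{\tilde v}/p(\mathbf c)$ to each pair in a common class $\mathbf c$. Since $\|\pi_0\|\le1$, this gives (C3).

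Finally, each of the finitely many maps $g\ne\id$ has finitely many fixed points in $I$, and $\mu$ has no atoms. So $x_n(\omega)\ne x_n(\tilde\omega)$ almost everywhere. For large $S$, the set where the inequality in (C2) fails has arbitrarily small mass, and we remove it. As $\beta(\Omega)>3/4$, mass at least $1/2$ remains.
\end{proof}

\subsection{Amplification}

In this subsection we assume that $\Phi$ is not linear and that $d<\min\{1,h/\chi\}$. Let $L$ be given by Proposition \ref{prop:start}. Put
\[
c:=\min\{1,c_1,c_2,c_3,c_4\},\qquad\delta:=c/5,\qquad C_1:=1+6\log(1/\theta),
\]
where $c_3$ is omitted if $\Phi$ is projective. Fix an integer $M\ge3$ with
\begin{equation}\label{eq:M}
\delta M\ge2\log|\Lambda|\qquad\text{and}\qquad C_1/(M-2)<c.
\end{equation}

\begin{prop}\label{prop:step}
For all sufficiently large $m$, the following holds for every $n\le Lm$ and every $S\ge1$. Put $n':=n+m$, $m':=Mn'$ and
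\[
S':=\begin{cases}S+m&\text{if $\Phi$ is projective or }S\le2^{cm},\\
\theta^{-6m}S^2&\text{otherwise.}\end{cases}
\]
If there is an $(n,m,S)$-coupling of mass $a\ge1/4$, then there is an $(n',m',S')$-coupling of mass at least $a-O(2^{-\delta m})$.
\end{prop}

\begin{proof}
Let $P$ be the given coupling. By (C2), after deleting null elements of $\cL$, we have $\|g-\id\|_I\ge2^{-S}$ for all $g\in\cL$. Note that $m'\le M(L+1)m$, so errors of size $o(m')$ are $o(m)$. Put
\[
w:=\omega[n,m],\qquad u:=\omega[n',m'],\qquad x:=x_{n'}(\omega),\qquad\tilde x:=x_{n'}(\tilde\omega).
\]
By (C2), we have $x=g^w(\tilde x)$. Since $\vp_w$ is a contraction, we also have $|t_w(\tilde x)|\ge2^{-S}$.

Write $\lambda:=\pi\times p^m\times\mu$. By (C3), the law of $(g,w,\tilde x)$ is at most $2^{\delta m}\lambda$. Also by (C3), the law of $(g,w,x,u)$ has density at most $2^{\delta m}q_u(x)$ with respect to $\lambda$ times counting measure.

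\emph{Step 1: removing two small sets.} Since $g^w(\tilde x)\in x_{n'}(\Omega)$, Proposition \ref{prop:end} with $B:=RM(L+1)+1$ shows that
\begin{equation}\label{eq:small}
\|t_w\|_{U_3}\le2^{-Rm'-1}
\end{equation}
outside a set of mass at most $2^{(\delta-c)m}$. Remove that set. Remove also the set on which the $P$-law of $(g,w,x)$ has $\lambda$-density below $2^{-\delta m}$, which has mass at most $2^{-\delta m}$. Call the remaining measure $Q$. Both removed sets are determined by $(g,w,x)$.

\emph{Step 2: the word $w$ remains random after $u$ is revealed.} By Step 1 and Lemma \ref{lem:typ}(2), at $Q$-almost every point the conditional probability of the observed $u$, given $(g,w,x)$, is at most
\[
2^{2\delta m}q_u(x)\le2^{2\delta m-\Delta m'+o(m)}.
\]
The triples $(g,w,x)$ and $(g,w,\tilde x)$ determine each other, because $g^w$ is injective on $I$. Also $u\in\cU_{n',m'}(\tilde x)$, by \eqref{eq:small}.

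Set $Z:=(g,\tilde x,u)$. We conclude that the $Q$-law of $(Z,w)$ is at most $\zeta\times p^m$, where $\zeta$ has density
\[
2^{3\delta m-\Delta m'+o(m)}\,1_{\{u\in\cU_{n',m'}(\tilde x)\}}
\]
with respect to $\pi\times\mu$ times counting measure. By Corollary \ref{cor:count}(1),
\begin{equation}\label{eq:zeta}
\|\zeta\|\le2^{4\delta m}.
\end{equation}

\emph{Step 3: resampling.} Form $Q\times_ZQ$. Denote the two copies of $\omega,w,x$ by $\omega^{(i)},w_i,x^{(i)}$ for $i=1,2$, and put
\[
g':=g^{w_1}\circ(g^{w_2})^{-1}.
\]
By \eqref{eq:small} and Rouch\'e's theorem, $g'$ is holomorphic on $U_2$, real on the real axis, and within $2^{-Rm'}$ of the identity. In the projective case it is M\"obius in the coordinate $\kappa$. The triple $(g,w_1,w_2)$, and hence $g'$, takes at most $|\Lambda|^{2n'}$ values.

Consider the law of $(\omega^{(1)},\omega^{(2)},g')$. It satisfies (C1). By \eqref{eq:M} we have $|\Lambda|^{2n'}\le2^{\delta m'}$, so (C3) holds with the uniform measure on the values of $g'$. The two sequences share the block $u$, and $x^{(1)}=g'(x^{(2)})$. It remains to show that
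\begin{equation}\label{eq:goal}
|x^{(1)}-x^{(2)}|=|t_{w_1}(\tilde x)-t_{w_2}(\tilde x)|\ge2^{-S'}
\end{equation}
outside a set of mass $O(2^{-\delta m})$. Once that set is removed we also have $g'\ne\id$, so $g'\in\cG_{m'}$.

\emph{Step 4: separation.} Suppose first that $\Phi$ is projective or that $S\le2^{cm}$. By Lemma \ref{lem:flat} and Proposition \ref{prop:tame}, for fixed $(Z,w_1)$ the words $w_2$ with
\[
|t_{w_2}(\tilde x)-t_{w_1}(\tilde x)|\le2^{-m}|t_{w_1}(\tilde x)|
\]
have $p^m$-measure at most $2\cdot2^{-cm}$. By Lemma \ref{lem:rel} and \eqref{eq:zeta}, this event has mass at most $2\cdot2^{-\delta m}$. Outside it, \eqref{eq:goal} holds with $S'=S+m$.

In the remaining case put $T:=\theta^{-3m}S$. By Proposition \ref{prop:wild}, Lemma \ref{lem:rel} and \eqref{eq:zeta}, we have $\|t_{w_1}-t_{w_2}\|_I>2^{-T}$ outside a set of mass at most $2^{-\delta m}$. For each triple $(g,w_1,w_2)$ with this property, apply Lemma \ref{lem:zeros} to $t_{w_1}-t_{w_2}$ with
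\[
r:=\big(2^mT|\Lambda|^{2n'}\big)^{-1/\alpha},
\]
where $\alpha$ is the exponent in Lemma \ref{lem:nc}(1). Since $T\ge\theta^{-3m}$ and $m$ is large, we get
\[
|t_{w_1}-t_{w_2}|\ge r^{O(T)}\ge2^{-T^2}=2^{-S'}
\]
outside a subset of $I$ of $\mu$-measure $O(Tr^\alpha)=O(2^{-m}|\Lambda|^{-2n'})$. The law of $\tilde x$ is at most $\mu$, by (C1). A union bound over the triples therefore gives \eqref{eq:goal} outside a further set of mass $O(2^{-m})$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Phi$ is linear, the conjugacy carries $\mu$ to a self-similar measure with the same dimension, random walk entropy and Lyapunov exponent. The result then follows from Theorem \ref{thm:ss}.

Suppose that $\Phi$ is not linear. We know that $d\le\min\{1,h/\chi\}$. Assume for contradiction that the inequality is strict. For a large $m_0$, Proposition \ref{prop:start} gives an $(n_0,m_0,S_0)$-coupling of mass at least $1/2$, with $n_0=Lm_0$.

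Apply Proposition \ref{prop:step} repeatedly, obtaining parameters $(n_j,m_j,S_j)$. We have $n_{j+1}\le m_{j+1}$ and $m_{j+1}\ge Mm_j$. So the condition $n_j\le Lm_j$ persists, and the total loss of mass is $O(\sum_j2^{-\delta m_j})$. This is less than $1/4$ if $m_0$ is large. Hence a nonzero $(n_j,m_j,S_j)$-coupling exists for every $j$.

In both cases of Proposition \ref{prop:step} we have $\log S_{j+1}\le2\log S_j+C_1m_j$. Dividing by $m_{j+1}\ge Mm_j$ and using \eqref{eq:M}, we obtain
\[
\limsup_{j\to\infty}\frac{\log S_j}{m_j}\le\frac{C_1}{M-2}<c,
\]
whatever the value of $S_0$. Thus, for all large $j$, we have $S_j\le2^{cm_j}$ and therefore $S_{j+1}=S_j+m_j$. Dividing once more by $m_{j+1}$ gives
\[
\limsup_{j\to\infty}\frac{S_j}{m_j}\le\frac1{M-1}<R.
\]
This contradicts \eqref{eq:obstruction}, and the theorem follows.
\end{proof}

\end{document}
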